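\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\KK}{\mathrm{KK}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Boot}{\mathcal B}
\newcommand{\Pts}{\mathcal S}
\newcommand{\Cuntz}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Fl}{Fl}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
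\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title[Strongly self-absorbing actions on Kirchberg algebras]{Strongly self-absorbing actions of amenable groups and compact Lie groups on Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to cocycle conjugacy, the strongly self-absorbing, isometrically shift-absorbing actions of countable amenable groups and of compact Lie groups on Kirchberg algebras in the equivariant bootstrap class. The invariant is a set of prime ideals in representation rings, and we determine its range.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the problem of listing the strongly self-absorbing actions of a given group on Kirchberg algebras. For the trivial group, and under the universal coefficient theorem (UCT), the list is that of Toms and Winter \cite{TW}: it consists of $\Cuntz_2$, $\Cuntz_\infty$ and the tensor products of $\Cuntz_\infty$ with UHF-algebras of infinite type. These algebras are told apart by the set of prime fields over which their $\K$-theory with coefficients is non-zero. The sets that occur are the subsets of $\Spec\Z$ that are stable under generalisation, that is, under passing to smaller primes.

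For a group $G$ we replace $\Z$ by representation rings. A \emph{point} of $G$ is a pair $(C,\q)$, where $C\subseteq G$ is a compact abelian subgroup and $\q$ is a prime ideal of $R(C)=\Z[\widehat C]$ containing $1-\chi$ for no character $\chi\neq1$. Let $\Pts(G)$ be the set of conjugacy classes of points. For a compact Lie group $H$ we have $\Pts(H)=\Spec R(H)$. A subset of $\Pts(G)$ is called \emph{stable under generalisation} if its preimage in $\Spec R(H)$ is so for every compact open subgroup $H$. The \emph{support} of a $G$-$C^*$-algebra is the set of points $(C,\q)$ at which its $C$-equivariant $\K$-theory with coefficients in the residue field of $\q$ is non-zero, see Definition~\ref{def:supp}. We write $\Boot^G$ for the equivariant bootstrap class.

\begin{theorem}\label{thm:main}
Let $G$ be a countable amenable group or a compact Lie group. The support induces a bijection between
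\begin{itemize}
\item the cocycle conjugacy classes of strongly self-absorbing, isometrically shift-absorbing actions of $G$ on unital Kirchberg algebras that belong to $\Boot^G$, and
\item the subsets of $\Pts(G)$ that are stable under generalisation.
\end{itemize}
\end{theorem}

For countable groups, isometric shift-absorption just means pointwise outerness, and the list is written out in Example~\ref{ex:countable}. For compact groups, cocycle conjugacy may be replaced by conjugacy. If $G$ is finite, every action on the list is $\KK^G$-equivalent to a localisation of $\C$ at a multiplicative subset of $R(G)$. This fails for every compact Lie group of positive dimension, and the circle has strongly self-absorbing actions with non-zero $\K_1^{\T}$. Strongly self-absorbing actions in $\Boot^G$ on stably finite algebras are covered only up to $\KK^G$-equivalence.

Our strategy loosely resembles that of Bentmann and Dadarlat \cite{BD}. They classify continuous fields of Kirchberg algebras over $[0,1]$ by passing to finite approximations of the interval. There a UCT is available, and rationality of the $\K$-theory makes its $\mathrm{Ext}$-term vanish. Kirchberg's theorem then produces the isomorphism. We use the following counterparts of these three steps:
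\begin{itemize}
\item a countable amenable group is approximated by its finite subgroups, by the theorems of Higson--Kasparov \cite{HK} and Meyer--Nest \cite{MN};
\item at each point $(C,\q)$ there is a UCT without $\mathrm{Ext}$-term, because the coefficients form a field;
\item equivalences are lifted by the theorem of Gabe and Szab\'o \cite{GS}.
\end{itemize}
The hypothesis in \cite{BD} confines the algebras to the generic point of $\Spec\Z$. We avoid such a hypothesis by working at all points and showing that together they generate $\Boot^G$. This also gives the following result.

\begin{theorem}\label{thm:ideals}
For $G$ as in Theorem~\ref{thm:main}, the support induces a bijection between the localising tensor ideals of $\Boot^G$ and the subsets of $\Pts(G)$.
\end{theorem}

Strongly self-absorbing actions were introduced by Szab\'o \cite{Sz1}. For torsion-free amenable groups, outer actions on a strongly self-absorbing Kirchberg algebra are known to be unique \cite{Sz2,GS}; in that case $\Pts(G)=\Spec\Z$. The closest earlier work is that of Izumi and Ohara \cite{IO} on compact groups. To our knowledge, their classification covers the finite groups in which every element has prime power order. Equivariant universal coefficient theorems for finite groups $G$ are known after inverting $|G|$, and for cyclic groups of square-free order \cite{MNa1,MNa2}.

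For finite groups, Theorem~\ref{thm:ideals} is the classification predicted by the stratification conjecture of Dell'Ambrogio and Martos \cite{DMa}, who obtained it rationally and for groups whose non-trivial elements have prime order. The analogue for modules over the equivariant $\K$-theory spectrum of a finite group is proved in \cite{BCHNP}. Our use of residue objects follows Neeman \cite{Ne} and Dell'Ambrogio--Stanley \cite{DS}. The description of $\Spec R(H)$ by subgroups goes back to Segal \cite{Se}, and a reduction to cyclic subgroups in $\KK$-theory appears in \cite{AK}.

Section~\ref{sec:profinite} treats profinite groups. There the situation is the one found in \cite{BD}: finite approximation gives a classification if the $\K$-theory is rational, and the invariant ceases to be complete otherwise.

\section{Preliminaries}

Groups are locally compact and second countable, $C^*$-algebras are separable, and $\otimes$ is the minimal tensor product. We call a group \emph{admissible} if it is an amenable Lie group with compact identity component. Both theorems will be proved for all admissible groups, which include those of Theorem~\ref{thm:main}. An admissible group has countably many compact open subgroups, and each compact subgroup lies in one of them.

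\subsection{The equivariant bootstrap class}

The category $\KK^G$ is triangulated and has countable direct sums \cite{MN}. A triangulated subcategory is \emph{localising} if it is closed under isomorphisms and countable direct sums; it is then closed under retracts. We write $\gen{\mathcal C}$ for the localising subcategory generated by $\mathcal C$. Tensor products, restriction and induction are exact and commute with direct sums. For a closed subgroup $L$ we have
\[
\Ind_L^G(X)\otimes A\cong\Ind_L^G(X\otimes\Res_LA),
\]
and $\Ind_L^G$ is left adjoint to $\Res_L$ if $L$ is open. We often omit $\Res_L$ from the notation.

\begin{proposition}[\cite{HK}, {\cite[Theorem 8.5]{MN}}]\label{pro:HK}
Let $G$ be amenable. An object of $\KK^G$ is zero if its restrictions to all compact subgroups are zero.
\end{proposition}

\begin{proposition}[{see \cite[Section 6]{MN}}]\label{pro:cell}
Let $\mathcal C$ be a countable set of objects $X$ for which $\KK^G_*(X,-)$ has countable values and commutes with countable direct sums. Then every $A$ fits into an exact triangle $P\to A\to N$ with $P\in\gen{\mathcal C}$ and $\KK^G_*(X,N)=0$ for all $X\in\mathcal C$.
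\end{proposition}

\begin{definition}
For admissible $G$ put $\Boot^G=\gen{C_0(G/L): L\text{ compact}}$. A localising subcategory of $\Boot^G$ is a \emph{tensor ideal} if it is closed under tensoring with objects of $\Boot^G$.
\end{definition}

Every object of $\Boot^G$ is $\KK^G$-equivalent to a nuclear algebra, since the objects with this property form a localising subcategory.

Let $H$ be a compact Lie group. It has countably many conjugacy classes of closed subgroups $L$, and $C(H/L)$ is dualisable in $\KK^H$ \cite{DEM}. Hence $\KK^H_*(C(H/L),-)$ is countable and commutes with direct sums. A compact smooth $H$-manifold $M$ is a finite $H$-CW-complex \cite{Il}, so that
\begin{equation}\label{eq:manifold}
C(M)\in\gen{C(H/L): L\text{ an isotropy group of }M}.
\end{equation}

\begin{lemma}[\cite{At}]\label{lem:flag}
Let $H$ act on the manifold $\Fl_n$ of complete flags in $\C^n$ through a homomorphism $H\to PU(n)$. Then $\C$ is a retract of $C(\Fl_n)$ in $\KK^H$.
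\end{lemma}

\begin{proof}
The Dolbeault operator gives a left inverse of the unit map, because its equivariant index $\sum_j(-1)^jH^j(\Fl_n,\mathcal O)$ is the trivial representation.
\end{proof}

\begin{remark}
The class $\Boot^H$ is the bootstrap class of \cite{DEM}, which is generated by the algebras $\Ind_L^HM_n$ for arbitrary actions of closed subgroups $L$ on $M_n$. Indeed, $M_n$ is a retract of $M_n\otimes C(\Fl_n)$ in $\KK^L$. Each isotropy group of $\Fl_n$ acts on $M_n$ through a maximal torus of $PU(n)$, hence by a linear representation. So $M_n\in\Boot^L$ by \eqref{eq:manifold}.
\end{remark}

\subsection{Cones and localisations}

Let $H$ be compact. The countable ring $R(H)=\KK^H(\C,\C)$ acts on every object of $\KK^H$ by tensoring. Let $A/r=A\otimes\C/r$ be the cone of $r\in R(H)$ acting on $A$. Then $r^2$ acts as zero on $A/r$, and $A/rs\in\gen{A/r,A/s}$ by the octahedral axiom.

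For an ideal $I$ with chosen generators $r_1,\dots,r_k$ put $\Kos(I)=\bigotimes_i\C/r_i$. This object is dualisable, and self-dual up to suspension. Every element of $I$ acts nilpotently on it. If $r^n$ acts as zero on $A$, then $A$ is a retract of $A/r^n$. By induction on $k$,
\begin{equation}\label{eq:nil}
A\in\gen{A\otimes\Kos(I)}\quad\text{if all elements of $I$ act nilpotently on $A$.}
\end{equation}

For a multiplicative set $S\subseteq R(H)$, let $S^{-1}\C$ be the homotopy colimit of a sequence $\C\to\C\to\cdots$ of elements of $S$ in which each element occurs infinitely often. Put $S^{-1}A=A\otimes S^{-1}\C$. Then $S$ acts invertibly on $S^{-1}A$, we have $\K^L_*(S^{-1}A)=S^{-1}\K^L_*(A)$ for closed $L\subseteq H$, and
\begin{equation}\label{eq:loc}
\text{the cone of }A\to S^{-1}A\text{ lies in }\gen{A/s:s\in S}.
\end{equation}
We use the notations $A_\p$ and $A[1/r]$ as for modules.

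If $H$ is a compact Lie group, then $R(H)$ is Noetherian, and $R(L)$ is a finite $R(H)$-module for every closed subgroup $L$ \cite[Section 3]{Se}. Thus $\K^H_*(\Kos(I))$ is finitely generated. Nakayama's lemma and induction on the number of generators give
\begin{equation}\label{eq:Nak}
\K^H_*(\Kos(I))_\p\neq0\quad\text{for all primes }\p\supseteq I.
\end{equation}

Finally, let $\T_\chi$ be the circle on which $H$ acts through a character $\chi$. The pair consisting of the disc and its boundary, together with Bott periodicity, shows that
\begin{equation}\label{eq:Euler}
C(\T_\chi)\cong\C/(1-\chi).
\end{equation}

\subsection{Actions on Kirchberg algebras}

In this subsection $G$ is amenable. An action $\gamma$ on a unital algebra $D$ is \emph{strongly self-absorbing} if $\id\otimes1\colon D\to D\otimes D$ is approximately unitarily equivalent to a cocycle conjugacy $(\psi,u)$. This means that there are unitaries $v_n\in D\otimes D$ with $v_n(d\otimes1)v_n^*\to\psi(d)$ for all $d\in D$, and $v_n(\gamma\otimes\gamma)_g(v_n)^*\to u_g$ uniformly on compact sets. This is the terminology of \cite{Sz3}; in \cite{Sz1} such actions are called semi-strongly self-absorbing.

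\begin{lemma}\label{lem:ssa}
Let $D$ be strongly self-absorbing, $C\subseteq G$ a compact subgroup and $X$ a $C$-$C^*$-algebra. Then $\id\otimes1$ induces an isomorphism $\K^C_*(D\otimes X)\to\K^C_*(D\otimes D\otimes X)$.
\end{lemma}

\begin{proof}
Let $j\colon(D\otimes X)\rtimes C\to(D\otimes D\otimes X)\rtimes C$ be induced by $\id\otimes1$. The maps $\operatorname{Ad}(v_n)\circ j$ converge pointwise to the isomorphism induced by $(\psi,u)$.
\end{proof}

A \emph{Kirchberg $G$-algebra} is a Kirchberg algebra with an isometrically shift-absorbing action in the sense of \cite[Section 3]{GS}. For discrete $G$ the condition is equivalent to pointwise outerness. In general it asks for certain isometries in the central sequence algebra. It therefore passes to cocycle perturbations, to corners by invariant projections, and to tensor products with unital algebras.

\begin{proposition}[{\cite[Sections 3, 5 and 6]{GS}}]\label{pro:GS}\
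\begin{enumerate}
\item Every nuclear $G$-$C^*$-algebra is $\KK^G$-equivalent to a strongly stable Kirchberg $G$-algebra $B$ \textup(see also \cite{OS}\textup). Every element of $\KK^G(\C,B)$ is represented by an injective cocycle morphism.
\item A $\KK^G$-equivalence between stable Kirchberg $G$-algebras is induced by a cocycle conjugacy. So is an equivalence between unital Kirchberg $G$-algebras that preserves the class of the unit map. In the unital case it is induced by a conjugacy if $G$ is compact.
\item Two unital cocycle morphisms between unital Kirchberg $G$-algebras with the same $\KK^G$-class are asymptotically unitarily equivalent.
\end{enumerate}
\end{proposition}

An \emph{idempotent} is a morphism $\eta\colon\C\to E$ in $\KK^G$ such that $\id_E\otimes\eta$ is invertible. Equivalently, $P\otimes E=0$, where $P$ is the fibre of $\eta$. Isomorphisms of idempotents are required to commute with the maps from $\C$.

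\begin{corollary}\label{cor:realise}
Let $\eta\colon\C\to E$ be an idempotent with $E$ nuclear. Then $\eta$ is isomorphic to the unit map of a unital Kirchberg $G$-algebra $D$. This $D$ is strongly self-absorbing and is unique up to cocycle conjugacy.
\end{corollary}

\begin{proof}
By Proposition~\ref{pro:GS}(1) we may assume that $E$ is a Kirchberg $G$-algebra and that $\eta$ is given by an injective cocycle morphism $(\varphi,u)$. The projection $e=\varphi(1)$ is full and is fixed by the action perturbed by $u$. So $D=eEe$ has the required unit map. Uniqueness is part~(2).

The map $\id\otimes1\colon D\to D\otimes D$ is a unital $\KK^G$-equivalence. By~(2) it has the class of a cocycle conjugacy, and by~(3) the two are asymptotically unitarily equivalent.
\end{proof}

\section{Approximation by compact subgroups}

From now until the end of Section~\ref{sec:results}, the group $G$ is admissible.

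\begin{proposition}\label{pro:local}
Restriction to a compact subgroup $H$ maps $\Boot^G$ into $\Boot^H$. Conversely, $A\in\Boot^G$ if $\Res_HA\in\Boot^H$ for all compact open subgroups $H$. The class $\Boot^G$ contains $\C$ and is closed under tensor products.
\end{proposition}

\begin{proof}
The space $G/L$ is a countable disjoint union of compact smooth $H$-manifolds, so the first claim follows from \eqref{eq:manifold}.

For the converse, apply Proposition~\ref{pro:cell} to the objects $C_0(G/L)=\Ind_H^GC(H/L)$ with $L\subseteq H$ and $H$ compact open. We obtain a triangle $P\to A\to N$ with $P\in\Boot^G$. Then $\Res_HN$ lies in $\Boot^H$, and $\KK^H_*(C(H/L),N)=0$ for all $L$. Hence $\Res_HN=0$, and $N=0$ by Proposition~\ref{pro:HK}.

The last claim is thereby reduced to compact groups, where it follows from \eqref{eq:manifold} applied to $H/L\times H/L'$.
\end{proof}

Let $x=(C,\q)$ be a point of $G$ and let $k$ be the residue field of $\q$. The group $\widehat C$ embeds into $k^\times$. It is therefore isomorphic to $\Z^m\times\Z/n$ with $n$ invertible in $k$. Since $R(C)[1/n]$ is smooth over $\Z$, the local ring $R(C)_\q$ is regular. Choose $r_1,\dots,r_d\in\q$ forming a regular system of parameters, and put
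\[
\kappa_x=\C_\q\otimes\C/r_1\otimes\dots\otimes\C/r_d\in\Boot^C,
\qquad T_x=\Ind_C^G\kappa_x\in\Boot^G.
\]
Then $\K^C_1(\kappa_x)=0$ and $\K^C_0(\kappa_x)=k$, generated by the canonical map $\C\to\kappa_x$. The next lemma is the UCT without $\mathrm{Ext}$-term mentioned in the introduction.

\begin{lemma}\label{lem:field}
Let $A$ be a $C$-$C^*$-algebra.
\begin{enumerate}
\item If $A$ is induced from a proper closed subgroup of $C$, then $A\otimes\kappa_x=0$.
\item If $A\in\Boot^C$, then $\K^C_*(A\otimes\kappa_x)$ is a graded vector space over $k$. The object $A\otimes\kappa_x$ is a direct sum of copies of $\kappa_x$ and of its suspension, indexed by a homogeneous basis.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a character $\chi\neq1$ that is trivial on the subgroup. Then $1-\chi$ acts as zero on $A$ and invertibly on $\kappa_x$.

(2) The object $Y_i=\C_\q/r_i$ has $\K^C_1(Y_i)=0$ and $\K^C_0(Y_i)=R(C)_\q/(r_i)$. By \eqref{eq:loc} we have $\KK^C_*(\C_\q,Y_i)=\K^C_*(Y_i)$. The triangle defining $Y_i$ thus shows that $\KK^C_0(Y_i,Y_i)$ embeds into $\K^C_0(Y_i)$. So $r_i$ acts as zero on $Y_i$, hence on $Y=A\otimes\kappa_x$. The elements outside $\q$ act invertibly on $Y$. It follows that $\K^C_*(Y)$ is a vector space over $k$, and that the canonical map $Y\to Y\otimes\kappa_x$ has a left inverse $\mu$.

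A class $\xi\colon\C\to Y$ extends to the morphism $\mu\circ(\xi\otimes\id)\colon\kappa_x\to Y$, and odd classes extend to the suspension of $\kappa_x$. Doing this for a homogeneous basis, we get a morphism from a direct sum as in the statement to $Y$ that is invertible on $\K^C_*$. By~(1) we have $Y\in\gen{\kappa_x}\subseteq\gen\C$. So the cone of this morphism lies in $\gen\C$ and has no $\K^C_*$; hence it is zero.
\end{proof}

\begin{definition}\label{def:supp}
The \emph{support} of $A\in\Boot^G$ is
\[
\supp A=\{x=(C,\q):\K^C_*(A\otimes\kappa_x)\neq0\}\subseteq\Pts(G).
\]
\end{definition}

If $\kappa'_x$ comes from other parameters, then $\kappa_x\otimes\kappa_x'$ is non-zero. By Lemma~\ref{lem:field} it is a sum of suspensions of $\kappa_x$, and also of $\kappa_x'$. So the condition is independent of the parameters, and it is invariant under conjugation. The objects supported in a given set form a localising subcategory, and $\supp\C=\Pts(G)$. Inducing the decomposition of Lemma~\ref{lem:field}, we find that
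\begin{equation}\label{eq:Tx}
A\otimes T_x\text{ is a direct sum of suspensions of }T_x,
\end{equation}
where the sum is non-empty precisely if $x\in\supp A$. If $G$ is compact, we write $\p(x)$ for the preimage of $\q$ in $R(G)$.

\begin{lemma}\label{lem:supp}
Let $A,B\in\Boot^G$.
\begin{enumerate}
\item $\supp(A\otimes B)=\supp A\cap\supp B$.
\item If $G$ is compact, then
\begin{align*}
\supp(A/r)&=\{x\in\supp A:r\in\p(x)\},\\
\supp(S^{-1}A)&=\{x\in\supp A:S\cap\p(x)=\emptyset\}.
\end{align*}
\item If $H\subseteq G$ is compact open and $X\in\Boot^H$, then $\supp\Ind_H^GX$ is the image of $\supp X$ under $\Pts(H)\to\Pts(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(1) follows from Lemma~\ref{lem:field}(2). An element $r\in R(G)$ acts on $\K^C_*(A\otimes\kappa_x)$ by its image in $k$, which gives~(2). For~(3), the restriction of $\Ind_H^GX$ to $C$ is the direct sum, over the double cosets $CgH$, of the algebras induced from $C\cap gHg^{-1}$ by the conjugates of $X$. By Lemma~\ref{lem:field}(1), only the summands with $C\subseteq gHg^{-1}$ contribute.
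\end{proof}

\begin{proposition}\label{pro:generate}
The objects $T_x$ generate $\Boot^G$ as a localising subcategory.
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the subcategory they generate. It is a tensor ideal by \eqref{eq:Tx}, so it suffices to show that $\C\in\mathcal L$.

Suppose first that $G$ is compact and abelian, and that $\C\notin\mathcal L$. As $R(G)$ is Noetherian, there is an ideal $I$ that is maximal among those for which, with some choice of generators, $X=\Kos(I)$ is not in $\mathcal L$. This ideal is proper, and $X/s\in\mathcal L$ for all $s\notin I$. If $s,t\notin I$, then $X/st\in\mathcal L$, so $st\notin I$ by \eqref{eq:nil}. Thus $I$ is prime. By \eqref{eq:loc}, the localisation $X_I$ is not in $\mathcal L$ either.

The characters $\chi$ with $1-\chi\in I$ form a subgroup of $\widehat G$. Let $\chi_1,\dots,\chi_l$ generate it, and let $C$ be their common kernel. Then $R(C)=R(G)/(1-\chi_1,\dots,1-\chi_l)$. So $I$ is the preimage of a prime $\q\subseteq R(C)$, and $x=(C,\q)$ is a point. By \eqref{eq:nil} and \eqref{eq:Euler},
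\[
X_I\in\gen{X_I\otimes C(\T_{\chi_1}\times\dots\times\T_{\chi_l})}.
\]
All isotropy groups of this torus equal $C$. Hence \eqref{eq:manifold} gives
\[
X_I\in\gen{X_I\otimes C(G/C)}=\gen{\Ind_C^G\Res_CX_I}.
\]
On $\Res_CX_I$, the elements of $\q$ act nilpotently and all other elements of $R(C)$ act invertibly. By \eqref{eq:nil} and Lemma~\ref{lem:field},
\[
\Res_CX_I\in\gen{\Res_CX_I\otimes\kappa_x}\subseteq\gen{\kappa_x}.
\]
So $X_I\in\gen{T_x}\subseteq\mathcal L$, a contradiction.

Next let $G$ be compact. By the abelian case and induction in stages, $C(G/L)\in\mathcal L$ for every closed abelian subgroup $L$. A faithful representation $G\subseteq U(n)$ yields an action on $\Fl_n$ with abelian isotropy groups. So $\C\in\mathcal L$ by \eqref{eq:manifold} and Lemma~\ref{lem:flag}.

For general $G$, induction from compact subgroups $L$ now shows that $\mathcal L$ contains all generators $C_0(G/L)$.
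\end{proof}

\begin{corollary}\label{cor:detect}
Every $A\in\Boot^G$ lies in $\gen{T_x:x\in\supp A}$. In particular, $A=0$ if $\supp A=\emptyset$.
\end{corollary}

\begin{proof}
Tensor the relation $\C\in\gen{T_x:x\in\Pts(G)}$ with $A$ and use \eqref{eq:Tx}.
\end{proof}

The following fact is essentially contained in \cite{Se}. We include a proof in the form we need.

\begin{proposition}\label{pro:spec}
For a compact Lie group $H$, the map $x\mapsto\p(x)$ is a bijection $\Pts(H)\to\Spec R(H)$. Under this bijection, $\supp\Kos(\p)_\p=\{\p\}$.
\end{proposition}

\begin{proof}
The object $\Kos(\p)_\p$ is non-zero by \eqref{eq:Nak}, so its support is non-empty. By Lemma~\ref{lem:supp}(2), this support is the fibre over $\p$. It remains to show that two points $(C_1,\q_1)$ and $(C_2,\q_2)$ in the same fibre are conjugate.

Embed their residue fields into one field $k$, compatibly on the residue field of $\p$. We get homomorphisms $\varphi_i\colon R(C_i)\to k$ with kernels $\q_i$ that agree on $R(H)$. The subgroup of $k^\times$ generated by $\varphi_1(\widehat C_1)$ and $\varphi_2(\widehat C_2)$ is finitely generated with cyclic torsion. It therefore has an injective homomorphism $\iota$ into $\T$. Define $g_i\in C_i$ by $\chi(g_i)=\iota\varphi_i(\chi)$ for $\chi\in\widehat C_i$. No non-trivial character is trivial on $g_i$, so $g_i$ generates a dense subgroup of $C_i$.

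If a representation $V$ of $H$ has weights $\chi_1,\dots,\chi_n$ on $C_i$, then
\[
\prod_j\bigl(1+\varphi_i(\chi_j)t\bigr)=\sum_j\varphi_i(\Lambda^jV)t^j,
\]
and the right side does not depend on $i$. So $g_1$ and $g_2$ have the same eigenvalues in every representation of $H$, and hence are conjugate. The conjugation carries $C_1$ to $C_2$ and $\varphi_1$ to $\varphi_2$.
\end{proof}

\section{Classification results}\label{sec:results}

We begin with the tensor ideals, since Section~3 leaves little to do for them.

\begin{proof}[Proof of Theorem~\ref{thm:ideals}]
For $Z\subseteq\Pts(G)$, the objects supported in $Z$ form a localising tensor ideal $\Boot^G_Z$. Every singleton is the support of an object, by Proposition~\ref{pro:spec} and Lemma~\ref{lem:supp}(3). So different sets give different ideals.

Let $\mathcal L$ be a localising tensor ideal and let $Z$ be the union of the supports of its objects. By \eqref{eq:Tx}, $\mathcal L$ contains $T_x$ for all $x\in Z$. Hence $\mathcal L=\Boot^G_Z$ by Corollary~\ref{cor:detect}.
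\end{proof}

\begin{theorem}\label{thm:idem}
The support induces a bijection between the isomorphism classes of idempotents $\eta\colon\C\to E$ in $\Boot^G$ and the subsets of $\Pts(G)$ that are stable under generalisation. For $A\in\Boot^G$, the map $\id_A\otimes\eta$ is invertible if and only if $\supp A\subseteq\supp E$.
\end{theorem}

\begin{proof}
Let $P$ be the fibre of $\eta$. The supports of $P$ and $E$ cover $\supp\C=\Pts(G)$, and they are disjoint because $P\otimes E=0$. So the fibre $A\otimes P$ of $\id_A\otimes\eta$ has support $\supp A\setminus\supp E$. The last assertion now follows from Corollary~\ref{cor:detect}. If $E'$ is another idempotent with the same support, then both maps in $E\to E\otimes E'\leftarrow E'$ are invertible. This proves injectivity.

\emph{The support is stable under generalisation.} After restriction we may assume that $G$ is compact. Suppose that the claim fails. Since Noetherian local rings have finite dimension, there are then primes $\p'\subset\p$ with no prime between them such that $\p\in\supp E$ and $\p'\in\supp P$. Choose $r\in\p\setminus\p'$. The object $Y=\Kos(\p')_\p$ has support $\{\p',\p\}$. By Lemma~\ref{lem:supp} and Corollary~\ref{cor:detect},
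\[
(P\otimes Y)/r=0,\qquad (E\otimes Y)[1/r]=0 .
\]
Consider the exact sequence
\[
\K^G_*(P\otimes Y)\to\K^G_*(Y)\to\K^G_*(E\otimes Y).
\]
The middle term is finitely generated over $R(G)_\p$. The image $M$ of the first map satisfies $rM=M$, so it is zero by Nakayama's lemma. Thus the middle term embeds into the last one, every element of which is killed by a power of $r$. Hence $\K^G_*(Y)_{\p'}=0$, contrary to \eqref{eq:Nak}.

\emph{Every such set $W$ occurs.} Let $Z$ be the complement of $W$. Consider the objects
\[
\Ind_H^G\bigl(\Kos(\p)\otimes C(H/L)\bigr),
\]
where $H$ is compact open, $L\subseteq H$ is closed, and $\p\in\Spec R(H)$ maps into $Z$. A countable Noetherian ring has countably many ideals, so there are countably many such objects up to isomorphism. Proposition~\ref{pro:cell} applies to them and gives a triangle $P\to\C\to E$ in $\Boot^G$.

The preimage of $Z$ in $\Spec R(H)$ contains all primes above $\p$. By Lemma~\ref{lem:supp}, the objects above are therefore supported in $Z$, and so is $P$. On the other hand, adjunction and the self-duality of $\Kos(\p)$ give
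\[
\KK^H_*\bigl(C(H/L),E\otimes\Kos(\p)\bigr)=0\quad\text{for all }L.
\]
So $E\otimes\Kos(\p)=0$ in $\Boot^H$, and $\p\notin\supp\Res_HE$. Every point of $G$ lies in a compact open subgroup, so $\supp E\subseteq W$. The two supports cover $\Pts(G)$. Thus $\supp E=W$ and $\supp P=Z$. Finally, $P\otimes E$ has empty support, hence is zero, and $\C\to E$ is an idempotent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D\in\Boot^G$ be strongly self-absorbing. By Lemma~\ref{lem:ssa}, the cone of $\id\otimes1\colon D\to D\otimes D$ has empty support. So the unit map of $D$ is an idempotent, by Corollary~\ref{cor:detect}. Cocycle conjugate actions are $\KK^G$-equivalent and thus have the same support. The statement now follows from Theorem~\ref{thm:idem} and Corollary~\ref{cor:realise}.
\end{proof}

The first step of this proof does not use pure infiniteness. Hence every strongly self-absorbing action in $\Boot^G$ is determined by its support up to $\KK^G$-equivalence. We write $D_W$ for the Kirchberg $G$-algebra with support $W$ provided by Theorem~\ref{thm:main}.

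\begin{corollary}
A Kirchberg $G$-algebra $A\in\Boot^G$ is cocycle conjugate to $A\otimes D_W$ if and only if $\supp A\subseteq W$. Moreover, $D_W\otimes D_{W'}$ is cocycle conjugate to $D_{W\cap W'}$.
\end{corollary}

\begin{proof}
The condition is necessary by Lemma~\ref{lem:supp}(1). If it holds, then $\id\otimes1\colon A\to A\otimes D_W$ is a $\KK^G$-equivalence by Theorem~\ref{thm:idem}. Since a Kirchberg algebra is stable or unital, Proposition~\ref{pro:GS}(2) applies. For the second claim, the unit map of $D_W\otimes D_{W'}$ is an idempotent with support $W\cap W'$.
\end{proof}

\begin{example}\label{ex:countable}
Let $G$ be a countable amenable group. In a point $(C,\q)$, the group $C$ is cyclic of some order $n$. Write $R(C)=\Z[t]/(t^n-1)$. Then $\q$ is a prime containing the cyclotomic polynomial $\Phi_n(t)$ and not containing $n$. In other words, it is a prime of $\Z[\zeta_n,1/n]$. We write $(C,0)$ for the point given by the zero ideal.

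For finite $H$ the ring $R(H)$ has dimension one, and the points $(C',0)$ are its minimal primes. By going-up, the maximal ideals above $(C',0)$ come from the maximal ideals of $R(C')$ containing $\Phi_{|C'|}(t)$. In residue characteristic $p$, these are the points $(C,\q)$ for which $C$ is the prime-to-$p$ part of $C'$.

The outer strongly self-absorbing actions of $G$ on Kirchberg algebras in $\Boot^G$ therefore correspond to the conjugation invariant sets $W$ of points with the following property. If $(C,\q)\in W$ has residue characteristic $p>0$, then $(C',0)\in W$ for every finite cyclic subgroup $C'\supseteq C$ in which $C$ has $p$-power index, including $C'=C$.
\end{example}

\begin{example}
Let $G$ be finite. We claim that every $D_W$ is $\KK^G$-equivalent to $S^{-1}\C$ for some multiplicative set $S\subseteq R=R(G)$. In particular, $\K^H_0(D_W)=S^{-1}R(H)$ and $\K_1^H(D_W)=0$ for all subgroups $H$. It suffices to find, for every prime $\p$, an element $r_\p$ such that $\p$ is the radical of $r_\p R$. The set $S$ generated by the $r_\p$ with $\p\notin W$ then gives an idempotent $S^{-1}\C$ with support $W$.

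The ring $R$ is an order in a product of number fields, so its Picard group is finite. If $\p$ is maximal of residue characteristic $p$, then the $\p$-primary component of $pR$ is invertible, and some power of it is principal. Now let $\p$ be minimal. We may assume $G\neq1$. Let $R'$ be the quotient of $R$ by the intersection of the other minimal primes. This is again an order, and $\p R'$ has finite index in it. By the previous case applied to $R'$, some element of $R'$ generates an ideal with the same radical as $\p R'$. A power of this element lifts to the required $r_\p\in\p$.
\end{example}

\begin{example}
Let $G$ be a compact Lie group of positive dimension, with maximal torus $T$. Since $R(T)$ is finite over $R(G)$, the ring $R(G)$ has a maximal ideal $\m$ of height at least two. Put $W=\Spec R(G)\setminus\{\m\}$. By the principal ideal theorem, every element of $\m$ lies in a prime belonging to $W$. So $D_W$ is not $\KK^G$-equivalent to any $S^{-1}\C$.

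For $G=\T$, take $\m=(p,1-t)\subseteq R=\Z[t^{\pm1}]$. The fibre of $\C\to D_W$ is the tensor product of the fibres of $\C\to\C[1/p]$ and $\C\to\C[1/(1-t)]$. Its $\K$-theory is the local cohomology module $H^2_\m(R)$, placed in even degree. This is a non-zero torsion group, and we obtain $\K_0^\T(D_W)=R$ and $\K^\T_1(D_W)\cong H^2_\m(R)$.
\end{example}

\section{A remark on profinite groups}\label{sec:profinite}

Let $G$ be profinite, with a decreasing basis $(N_n)$ of open normal subgroups. Put $\Boot^G=\gen{C(G/H):H\text{ open}}$. This class is closed under tensor products, and an object of it is zero if $\K^H_*$ vanishes on it for all open $H$. We call the object \emph{rational} if all these groups are vector spaces over $\Q$. A subset of $G$ is \emph{saturated} if it is invariant under conjugation and under the maps $g\mapsto g^u$ with $u\in\widehat\Z^\times$.

\begin{theorem}
The conjugacy classes of rational, strongly self-absorbing unital Kirchberg $G$-algebras in $\Boot^G$ correspond bijectively to the closed saturated subsets of $G$.
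\end{theorem}

\begin{proof}
By Lemma~\ref{lem:ssa} and Corollary~\ref{cor:realise}, we have to classify the rational idempotents in $\Boot^G$. For $g\in G$, let $C$ be the closed subgroup generated by $g$, and let $\q\subseteq R(C)$ be the kernel of evaluation at $g$. Then $R(C)_\q$ is a field, and the proof of Lemma~\ref{lem:field} applies with $d=0$. Put $F_g(A)=\K^C_*(A)_\q$ and $\supp A=\{g:F_g(A)\neq0\}$. As before, the support of a tensor product is the intersection of the supports.

Let $H$ be an open subgroup containing $g$, and let $\xi\in\K^H_*(A)$ vanish in $F_g(A)$. We claim that $f\xi=0$ for some $f\in R(H)$ that is non-negative as a class function and has $f(g)>0$. Choose $r\in R(C)$ with $r(g)\neq0$ that kills the restriction of $\xi$. We have $\K^C_*(A)=\varinjlim\K^{CN_n}_*(A)$. So for large $n$, the element $r$ is inflated from the finite group $CN_n/N_n$ and kills the restriction of $\xi$ to $CN_n\subseteq H$. By Frobenius reciprocity, $f=\Ind_{CN_n}^H(r\bar r)$ has the required properties.

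Suppose that $A$ is rational and has empty support. By compactness, each $\xi\in\K^H_*(A)$ is killed by a strictly positive sum of such functions $f$. This sum factors through a finite quotient of $H$, so it is invertible in $R(H)\otimes\Q$. Hence $A=0$. As in Theorem~\ref{thm:idem}, it follows that a rational idempotent $\eta\colon\C\to E$ is determined by its support.

An element $g$ lies in $\supp E$ if and only if $\eta\in\K^G_0(E)$ is non-zero in $F_g(E)$. By the claim, $\supp E$ is thus the common zero set of the annihilator of $\eta$ in $R(G)$. Such a set is closed and saturated. Conversely, let $W$ be closed and saturated. The indicator function of $WN_n$ belongs to $R(G/N_n)\otimes\Q$. Inverting the non-zero integers and suitable multiples of these functions gives a rational idempotent with support $\bigcap_nWN_n=W$.
\end{proof}

Without rationality, residue fields no longer suffice. The following example is in the spirit of Keller's counterexample to the generalised smashing conjecture \cite{Ke}.

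\begin{example}
Let $G=\Z_p$ act by translation on the solenoid $M=(\mathbb R\times\Z_p)/\Z$. The algebra $C(G)$ is the homotopy colimit of the algebras $C(\Z/p^n)$, and $M$ is a mapping torus over $G$. So $C(M)\in\Boot^G$. Let $J$ and $\Gamma$ be the fibres of $\C\to C(M)$ and $\C\to\C[1/p]$. Put $P=\Gamma\otimes J$, and let $E$ be the cone of $P\to\C$.

Let $J_0$ be $J$ with the trivial action. Its $\K$-theory is $\Z[1/p]$ in a single degree, so $p$ acts invertibly on $J_0$. The homeomorphism $(y,z)\mapsto(y-z,z)$ of $M\times M$ identifies $J\otimes C(M)$ with $J_0\otimes C(M)$. Hence $P\otimes C(M)=0$. We also have $P[1/p]=0$. Together these show that $P\otimes P\to P$ is invertible, so $\C\to E$ is an idempotent.

If $P$ were zero, then $p$ would act invertibly on $J$. The infinite group $R(G)/pR(G)$ would then be isomorphic to $\K^G_0(C(M)/p)$. But this group is finite, because $G$ acts freely on $M$ with quotient a circle. So $P\neq0$, and therefore $E\not\cong\C$.

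However, $P$ vanishes after inverting $p$, and also after restriction to the trivial subgroup. Every point $(C,\q)$ of $\Z_p$ of residue characteristic $p$ has $C=1$, so no residue field detects $P$. By Corollary~\ref{cor:realise}, the idempotents $\C$ and $E$ give two strongly self-absorbing, isometrically shift-absorbing actions of $\Z_p$ on $\Cuntz_\infty$ that are not cocycle conjugate, although they have the same support.
\end{example}

We do not know a complete invariant for the strongly self-absorbing actions of compact groups that are not Lie groups.

\end{document}
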